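\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sv}{\mathfrak s}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title[The two phases of heavy-tailed random matrices]{Localization, delocalization and local statistics for heavy-tailed random matrices}
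\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a normalized $n\times n$ symmetric matrix with independent symmetric $\alpha$-stable entries, $0<\alpha<2$. We prove that its spectral measure converges down to the optimal scale $1/n$, for every $\alpha$ and at every energy. We then identify the phase at all but finitely many energies, in terms of the explicit function $\Lambda_\alpha$ predicted in the physics literature. Where $\Lambda_\alpha>1$, which is everywhere if $\alpha\ge1$, the eigenvectors are completely delocalized and the local statistics are those of the GOE. Where $\Lambda_\alpha<1$, typical eigenvectors have bounded $L^1$-norm and the local statistics are Poisson.
\end{abstract}

\maketitle

\section{Introduction}

Let $0<\alpha<2$ and let $(X_{jk})_{1\le j\le k}$ be i.i.d.\ symmetric $\alpha$-stable variables, scaled so that $\bP(|X_{11}|\ge t)\sim t^{-\alpha}$ as $t\to\infty$. Put $X_{kj}=X_{jk}$ and
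$$A=n^{-1/\alpha}(X_{jk})_{1\le j,k\le n}.$$
We write $\lambda_1,\dots,\lambda_n$ for the eigenvalues of $A$ and $v_1,\dots,v_n$ for an orthonormal basis of eigenvectors. The measure $\mu_A=\frac1n\sum_j\delta_{\lambda_j}$ converges to a law $\mu_\alpha$ with a density $f_\alpha$, see \cite{BAG,BDG,BCC}.

Following Cizeau and Bouchaud \cite{CB}, Tarquini, Biroli and Tarzia \cite{TBT} predicted the following picture. For $\alpha\ge1$, the eigenvectors are delocalized and the local statistics are those of the GOE at every energy. For $\alpha<1$, this holds up to a mobility edge, which solves an explicit equation $\Lambda_\alpha(E)=1$. Beyond the edge, each eigenvector is carried by a bounded number of coordinates and the statistics are Poisson.

Bordenave and Guionnet \cite{BG13} proved that $\mu_A$ converges on intervals of length $n^{-\rho}(\log n)^2$, with $\rho=\rho(\alpha)\le1/2$, away from a finite set of energies. They deduced a partial delocalization for $\alpha>1$. For $\alpha<2/3$ and large energies, they showed that the mass of the eigenvectors in a short interval lies on $n^{1-c}$ coordinates. Small energies were treated in \cite{BG17}. Aggarwal, Lopatto and Yau \cite{ALY} obtained $\|v_j\|_\infty\le n^{-1/2+\e}$ and GOE statistics in two regions: $\alpha>1$ and $E\ne0$; and $|E|$ small, with $\alpha$ outside a countable set. They point out that their estimates give a local law on the scale $n^{-1+\e}$ in these regions.

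Aggarwal, Bordenave and Lopatto \cite{ABL} established the role of $\Lambda_\alpha$ for the limiting operator on the Poisson weighted infinite tree. They prove delocalization on $\{\Lambda_\alpha>1\}$ and localization on the unbounded components of $\{\Lambda_\alpha<1\}$. For $A$, these are statements about averages over a spectral window which shrinks only after $n\to\infty$. To our knowledge, neither localization on boundedly many coordinates nor Poisson statistics were known at any finite energy. Poisson statistics are known for the extreme eigenvalues \cite{So,ABP}, and for models with diagonal disorder on regular graphs \cite{Ge}.

\subsection{Main results}

Our first result holds in both phases.

\begin{theorem}[Local convergence of the spectral measure]\label{th:law}
Let $0<\alpha<2$, let $K\subset\bR$ be compact and let $\delta>0$. There are $c,C>0$ such that for all $n$ and all intervals $I\subset K$,
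$$\bP\big(|\mu_A(I)-\mu_\alpha(I)|>\delta|I|\big)\le Ce^{-cn|I|}.$$
\end{theorem}

Thus \cite[Theorem 1.1]{BG13} holds with $\rho=1$, without logarithm and without exceptional energies. The scale cannot be improved, since $n\mu_A(I)$ is an integer.

Throughout, $\beta=\alpha/2$. Let $S,S'$ be independent positive variables with Laplace transform $\exp(-\Gamma(1-\beta)t^\beta)$. We shall see that for every $E\in\bR$ there is exactly one pair $b_+,b_->0$ such that
\begin{equation}\label{eq:real}
r=-\big(E+b_+^{1/\beta}S-b_-^{1/\beta}S'\big)^{-1}\quad\text{satisfies}\quad \bE\, r_\pm^\beta=b_\pm ,
\end{equation}
where $r_\pm=\max(\pm r,0)$. For $\alpha<1$, put $a_\pm=\bE\, r_\pm^\alpha$ and
\begin{equation}\label{eq:Lambda}
\Lambda_\alpha(E)=\frac{\alpha\,\Gamma(\frac{1-\alpha}2)^2}{4\,\Gamma(1-\alpha)}\left(a_++a_-+\sqrt{(a_+-a_-)^2+\frac{(a_++a_-)^2}{\sin^2(\pi\beta)}}\right).
\end{equation}
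This is the function $\lambda(E,\alpha)$ of \cite{TBT,ABL}. For $\alpha\ge1$ we set $\Lambda_\alpha=+\infty$. By Lemma \ref{le:Lambda}, if $\alpha<1$ then $\Lambda_\alpha$ is continuous, $\Lambda_\alpha(0)>1$, $\Lambda_\alpha$ vanishes at infinity, and $\{\Lambda_\alpha=1\}$ is finite.

\begin{theorem}[Delocalization of eigenvectors]\label{th:deloc}
Let $0<\alpha<2$ and let $K\subset\{\Lambda_\alpha>1\}$ be compact. There are $c,C>0$ such that, with probability at least $1-Ce^{-c(\log n)^2}$,
$$\max\{\|v_j\|_\infty:\lambda_j\in K\}\le 2(\log n)^{14/\alpha}\,n^{-1/2}.$$
\end{theorem}

\begin{theorem}[Localization of eigenvectors]\label{th:loc}
Let $0<\alpha<1$ and let $K\subset\{\Lambda_\alpha<1\}$ be compact. There is $C>0$ such that for all $T\ge1$ and all intervals $I_n\subset K$ with $|I_n|\ge1/n$,
$$\limsup_{n\to\infty}\ \frac1{n|I_n|}\,\bE\,\#\{j:\lambda_j\in I_n,\ \|v_j\|_1>T\}\le CT^{-\alpha/2}.$$
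\end{theorem}

A unit vector with $\|v\|_1\le T$ has squared mass at most $T^2/m$ outside its $m$ largest coordinates. So this is localization on a bounded number of coordinates, in the sense of \cite{CB}.

\begin{theorem}[Local statistics]\label{th:stat}
Let $0<\alpha<2$, $E\in\bR$ and $\Xi_n=\sum_j\delta_{n(\lambda_j-E)}$.
\begin{enumerate}
\item[(i)] If $\Lambda_\alpha(E)>1$, then $\Xi_n$ converges in law to the GOE bulk process with intensity $f_\alpha(E)$.
\item[(ii)] If $\Lambda_\alpha(E)<1$, then $\Xi_n$ converges in law to the Poisson process with intensity $f_\alpha(E)$.
\end{enumerate}
\end{theorem}

For $\alpha\ge1$ this proves the predictions of \cite{TBT} at every energy, including the cases $\alpha=1$ and $E=0$. For $\alpha<1$ it determines the phase at every non-critical energy. Three points are left open. First, we do not prove that $\Lambda_\alpha(E)=1$ has only one positive solution. This is proved in \cite{ABL} for $\alpha$ close to $0$ or to $1$, and there our theorems give a single mobility edge. Second, we do not describe the phase at the critical energies. Third, Theorem \ref{th:loc} covers all eigenvectors in a window of length $O(1/n)$, but in a fixed interval it allows a small proportion of exceptions.

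Let us indicate the origin of the tools. The fixed point equation comes from \cite{BAG,BDG,BCC,BG13}. The concentration argument is a variant of size-bias coupling \cite{GG}; rank one interlacing is used in a similar way in \cite{CGK}. Fractional moments go back to \cite{AM}. The linearized recursion and its symmetry go back to \cite{AAT}, and its reduction to a $2\times2$ matrix, as well as the weighted moments that we use, to \cite{TBT,ABL}. Instability is turned into delocalization on trees in \cite{AW,ABL}, by other arguments than ours. Replacing the small entries by a GOE matrix is the strategy of \cite{ALY}, and the Poisson limit is identified as in the Chen--Stein method \cite{Ch}. The main new point in the localized phase is the use of a \emph{harmonic} weight, in the spirit of Lloyd's model \cite{Ll}. It makes the contraction estimate hold without knowing beforehand that the resolvent is almost real.

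Section \ref{sec:quad} studies the quadratic form attached to one row. Theorem \ref{th:law} is proved in Section \ref{sec:law}. Section \ref{sec:deloc} deals with the region $\Lambda_\alpha>1$ and Section \ref{sec:loc} with the region $\Lambda_\alpha<1$. Three auxiliary lemmas are proved in the appendices.

\section{Estimates on quadratic forms}\label{sec:quad}

The spectral parameter $z\in\bC_+$ stays in a bounded set. We put $\eta=\Im z$ and
$$\kappa=\frac1{n\eta}.$$
Let $R=(A-z)^{-1}$ and $g_\mu(z)=\int(x-z)^{-1}\mu(dx)$. Let $B$ be the minor of $A$ without its first row and column, $G=(B-z)^{-1}$, $Y=(A_{1k})_{k\ge2}$ and $Q=Y^TGY$. Then
\begin{equation}\label{eq:schur}
R_{11}=-(z-A_{11}+Q)^{-1},\qquad R_{1j}=-R_{11}(GY)_j\quad(j\ge2).
\end{equation}
We write $\bE_1$ and $\bP_1$ for conditioning on $B$.

\subsection{Gaussian representation}

Let $m_\alpha=\bE|g|^\alpha$ for a standard Gaussian $g$, and let $\Pi(du)=\beta m_\alpha^{-1}u^{-1-\beta}du$ on $(0,\infty)$. We realize the entries as $A_{jk}=\sqrt{S_{jk}}\,g_{jk}$. Here $S_{jk}$ is the sum of the atoms of a Poisson process with intensity $\Pi/n$, the $g_{jk}$ are standard Gaussian, and all are independent. Indeed this variable is symmetric $\alpha$-stable with tail $t^{-\alpha}/n$. For the first row we write $Y_k=\sqrt{S_k}g_k$ and $D=\mathrm{diag}(\sqrt{S_k})$. We denote by $\cS$ the $\sigma$-algebra of the Poisson processes of this row, together with independent marks on their atoms.

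Theorem \ref{th:stat}(i) requires a slightly larger family. Put
$$t_n=\int_0^{1/n}u\,\Pi(du)=c\,n^{\beta-1}.$$
For $\tau,\tau'\in[0,1]$, the \emph{modified matrix} $A^{\tau,\tau'}$ is obtained by multiplying the intensity on $(0,1/n]$ by $\tau$ and adding $\tau'(1+\ind_{j=k})t_n/n$ to $S_{jk}$. Thus $A=A^{1,0}$. The results of this section, Proposition \ref{prop:fix} and Proposition \ref{prop:sup} are proved for all modified matrices, uniformly in $\tau,\tau'$, under the restriction
\begin{equation}\label{eq:restr}
\kappa\le(\log n)^{-10/\beta}.
\end{equation}
For $A$ itself this restriction is not imposed unless stated. In all cases,
\begin{equation}\label{eq:trunc}
\bE\min(S_k,x)\le Cx^{1-\beta}/n\qquad(x\ge1/n).
\end{equation}

For a finite measure $\nu$ on $[0,\pi]$, with mass $|\nu|$, let $\Sigma_\nu=\sum ve^{i\theta}$. The sum runs over the atoms $(v,\theta)$ of a Poisson process with intensity $\beta v^{-1-\beta}dv\,\nu(d\theta)$. Its law is continuous in $\nu$, and for $t\ge0$,
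\begin{equation}\label{eq:char}
\bE e^{it\Sigma_\nu}=e^{-\Gamma(1-\beta)t^\beta y(\nu)},\qquad y(\nu)=\int(-ie^{i\theta})^\beta\nu(d\theta).
\end{equation}
The number $y(\nu)$ lies in the cone $\cK=\{|\arg y|\le\pi\beta/2\}$, and $\Re y(\nu)$, $|y(\nu)|$ and $|\nu|$ are comparable. Every point of $\cK$ equals $y(\nu)$ for exactly one $\nu$ carried by $\{0,\pi\}$.

\subsection{Limit law and anti-concentration}

In this subsection $G$ may be any deterministic complex symmetric matrix of order at most $n$, with $\Im G$ positive semi-definite, such that
\begin{equation}\label{eq:ward}
d_k:=|G_{kk}|>0,\qquad\sum_l|G_{kl}|^2\le d_k/\eta .
\end{equation}
In particular $d_k\le1/\eta$. The Ward identity shows that \eqref{eq:ward} holds for a resolvent and for its principal submatrices. It also holds for $iH$ when $0<H\le1/\eta$ is real. We set
$$\nu_G=\frac1n\sum_kd_k^\beta\,\delta_{\arg G_{kk}}.$$

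\begin{lemma}[Limit of the quadratic form]\label{le:limit}
If $\kappa\to0$ and $\nu_G\to\nu$ weakly, then $Q\to\Sigma_\nu$ in law.
\end{lemma}

\begin{proof}
Consider first $\sum_kY_k^2G_{kk}$. The atoms below $1/n$ and the added constant contribute at most
$$\frac{2t_n}n\sum_kd_k\le Cn^{\beta-1}\eta^{\beta-1}|\nu_G|=C\kappa^{1-\beta}|\nu_G|$$
in $L^1$. So we may assume that the $Y_k$ are stable. Fix $\xi\in\bC$ and put $x_k=\Re(\bar\xi G_{kk})$. Since $\bP(X_{11}^2>t)\sim t^{-\beta}$ and $d_kn^{-1/\beta}\le\kappa$, we have uniformly in $k$
$$\bE e^{ix_kY_k^2}=1-n^{-1}\Gamma(1-\beta)(-ix_k)^\beta+o(d_k^\beta/n).$$
The product over $k$ converges to the characteristic function of $\Sigma_\nu$ at $\xi$.

For the off-diagonal part, fix $N\ge1$. By \eqref{eq:trunc}, the event that $S_k\le N$ and $S_kd_k\le N$ for all $k$ fails with probability at most $CN^{-\beta}(1+|\nu_G|)$. Given $\cS$, the off-diagonal part has second moment $2\sum_{k\ne l}S_kS_l|G_{kl}|^2$. By \eqref{eq:trunc} and \eqref{eq:ward}, the expectation of this sum on the above event is at most
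$$\frac{C_N}{n^2}\sum_kd_k^{\beta-1}\sum_l|G_{kl}|^2\le C_N\kappa|\nu_G|\to0 .\qedhere$$
\end{proof}

Let $\sv_1\ge\sv_2\ge\cdots$ be the singular values of $DGD$.

\begin{lemma}[Weakly coupled coordinates]\label{le:select}
Let $\cG$ be a set of indices with $\frac1n\sum_{k\in\cG}d_k^\beta\ge a$, and let $m\ge1$ satisfy $m(4m^2\kappa)^\beta\le a/2$. There is a random set $\mathcal T\subset\cG$ of size $m$, which depends only on the marked Poisson processes indexed by $\cG$, such that
$$|G_{kl}|\le\frac{\sqrt{d_kd_l}}{2m}\quad\text{for distinct }k,l\in\mathcal T.$$
The variable $\omega=\min_{k\in\mathcal T}S_kd_k$ satisfies $\sv_m\ge\omega/2$ and
$$\bP(\omega<x)\le m\exp(-c\,a\,x^{-\beta}/m)$$
for all $x>0$ (for all $x\ge\kappa$ in the case of a modified matrix).
\end{lemma}

\begin{proof}
Let $N(k)=\{l:|G_{kl}|>\sqrt{d_kd_l}/(2m)\}$; this set contains $k$. By \eqref{eq:ward}, $\sum_{l\in N(k)}d_l\le4m^2/\eta$. Jensen's inequality gives $\frac1n\sum_{l\in N(k)}d_l^\beta\le(4m^2\kappa)^\beta$.

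Use the marks to split each Poisson process into $m$ independent ones of equal intensity. At step $j$, let $k_j$ maximize $d_k$ times the largest atom of the $j$-th process at $k$, over $k\in\cG\setminus\bigcup_{j'<j}N(k_{j'})$. On this set of indices, $\frac1n\sum d_k^\beta\ge a/2$. So the maximum is below $x$ with conditional probability at most $\exp(-ax^{-\beta}/(2mm_\alpha))$. For $x\ge\kappa$ this computation involves only atoms larger than $x\eta\ge1/n$.

Take $\mathcal T=\{k_1,\dots,k_m\}$. The corresponding block of $DGD$ equals $\Delta(U+O)\Delta$, where $\Delta=\mathrm{diag}(\sqrt{S_kd_k})$, $U$ is diagonal unitary and $\|O\|\le1/2$. Its least singular value is at least $\omega/2$, and it is a lower bound for $\sv_m$.
\end{proof}

\begin{lemma}[Anti-concentration]\label{le:anti}
For every symmetric $G$ with $\Im G\ge0$, every $t\ge0$ and every $k$,
\begin{equation}\label{eq:det}
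\big|\bE[e^{itQ}\,|\,\cS]\big|,\ \big|\bE[g_k^2e^{itQ}\,|\,\cS]\big|\le\prod_j(1+4t^2\sv_j^2)^{-1/4}.
\end{equation}
If \eqref{eq:ward} holds, $|\nu_G|\ge a>0$ and $\kappa\le\kappa_0(a)$, then
\begin{equation}\label{eq:env}
|\bE e^{it(z+Q)}|\le C_a(1+t)^{-3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Put $N=-2itDGD$. The two expectations in \eqref{eq:det} equal $\det(1+N)^{-1/2}$ and $\det(1+N)^{-1/2}((1+N)^{-1})_{kk}$. Since $N+N^*\ge0$, we have $(1+N)^*(1+N)\ge1+N^*N$. This proves \eqref{eq:det}.

With $m=3$ in Lemma \ref{le:select}, the left side of \eqref{eq:env} is at most $C\,\bE(1+t(\omega\vee\eta))^{-3/2}$. It remains to note that $\bE(\omega\vee\eta)^{-3/2}\le C_a$. For a modified matrix, the event $\omega<\kappa$ contributes at most $3n^{3/2}\exp(-c\,a\kappa^{-\beta}/3)$, which is bounded by \eqref{eq:restr}.
\end{proof}

We shall combine these bounds with the formula
\begin{equation}\label{eq:gamma}
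(-iR_{11})^q=\frac1{\Gamma(q)}\int_0^\infty t^{q-1}e^{it(z-A_{11}+Q)}dt\qquad(0<q\le1),
\end{equation}
and with $|x|^q\le C_q\Re(-ix)^q$, valid for $x\in\bar\bC_+$ and $q<1$. For instance, under the assumptions of \eqref{eq:env},
\begin{equation}\label{eq:apriori}
\bE_1|R_{11}|^q\le C_{a,q}\qquad(0<q<1).
\end{equation}

\section{Local convergence of the spectral measure}\label{sec:law}

\subsection{The limit equation}

For $z\in\bar\bC_+$, $\Re y>0$ and $0<q\le1$, set
$$\varphi_{q,z}(y)=\frac1{\Gamma(q)}\int_0^\infty t^{q-1}e^{itz}e^{-\Gamma(1-\beta)t^\beta y}dt,\qquad\varphi_z=\varphi_{\beta,z}.$$
This function is continuous in $(z,y)$ and is bounded by $C(\Re y)^{-q/\beta}$. Scaling for $z\in i\bR_+$, followed by analytic continuation, gives
\begin{equation}\label{eq:entire}
\varphi_{q,z}(y)=(-iz)^{-q}\,\Psi_q\big(y(-iz)^{-\beta}\big)\qquad(z\ne0),
\end{equation}
where $\Psi_q$ is entire.

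Let $\nu\ne0$ and $r=-(z+\Sigma_\nu)^{-1}$. By \eqref{eq:char}, for $q<1$,
\begin{equation}\label{eq:moment}
\bE(-ir)^q=\varphi_{q,z}(y(\nu)),\qquad\bE|r|^q\le C_q|\nu|^{-q/\beta}.
\end{equation}
For real $z$ this follows from the case $z\in\bC_+$ by uniform integrability. Define the measure $T_z\nu$ on $[0,\pi]$ by
$$T_z\nu(f)=\bE\big[|r|^\beta f(\arg r)\big].$$
It is continuous in $(z,\nu)$, and $y(T_z\nu)=\varphi_z(y(\nu))$.

\begin{lemma}[Uniqueness up to the real axis]\label{le:unique}
For every $z\in\bar\bC_+$, the map $\varphi_z$ has exactly one fixed point $y(z)$ in $\cK\setminus\{0\}$. It lies in the interior of $\cK$, it depends continuously on $z$, and $\varphi_z'(y(z))\ne1$.
\end{lemma}

\begin{proof}
Suppose that $y=y(b\delta_0)$ is a fixed point, with $b>0$. By \eqref{eq:moment}, $r>0$ almost surely. But $\Sigma_{b\delta_0}$ is positive and unbounded, so $\Re r<0$ with positive probability. The other boundary ray is excluded in the same way.

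The map $\varphi_z$ is a holomorphic self-map of the interior of $\cK$. It is not the identity, since it vanishes at infinity. By the Schwarz lemma it has at most one fixed point there, and its derivative at such a point is not $1$.

For $z\in\bC_+$, $\varphi_z$ extends to a continuous self-map of $\cK\cap\{|y|\le\eta^{-\beta}\}$ which does not fix $0$. Brouwer's theorem gives a fixed point. The fixed points are bounded, because $|\varphi_z(y)|\le C/|y|$. They stay away from $0$ when $z$ is bounded: if $\nu\to0$ then $\Sigma_\nu\to0$, and $\Re\varphi_z(y(\nu))\ge c\,\bE|r|^\beta$ does not tend to $0$. Existence for real $z$ and continuity now follow by compactness and uniqueness.
\end{proof}

For real $E$, let $\nu_E=b_+\delta_0+b_-\delta_\pi$ be defined by $y(\nu_E)=y(E)$. Then $b_\pm>0$ is the unique solution of \eqref{eq:real}. The variable $E+\Sigma_{\nu_E}$ has a continuous positive density, denoted by $p_E$. It is known that $g_{\mu_\alpha}(z)=i\varphi_{1,z}(y(z))$, see \cite{BAG} or \cite[Section 3.2]{BG13}. Hence $g_{\mu_\alpha}$ is continuous on $\bar\bC_+$, and Fourier inversion gives $f_\alpha(E)=p_E(0)>0$.

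\subsection{Approximate fixed point equation}

Let $\dd$ be the bounded Lipschitz distance between finite measures on $[0,\pi]$.

\begin{proposition}[Approximate fixed point equation]\label{prop:fix}
Let $\cZ\subset\bC_+$ be bounded. There are $0<a_0<a_1$ with the following property. For each $\delta>0$ there are $c,C>0$ such that for every $z\in\cZ$, with probability at least $1-Ce^{-cn\eta}$, we have $a_0\le|\nu_R|\le a_1$ and
$$\dd(\nu_R,T_z\nu_R)+|y(\nu_R)-y(z)|+|\Im g_{\mu_A}(z)-\Im g_{\mu_\alpha}(z)|\le\delta .$$
\end{proposition}

\begin{proof}
We may assume that $\kappa$ is small. We use Lemma \ref{le:delete} and its notation: $L$ is the empirical law of the $R_{kk}$, and $L'$ that of the $G_{kk}$. For a law $L$ on $\bar\bC_+$, let $\nu[L](f)=\int|x|^\beta f(\arg x)L(dx)$, so that $\nu[L]=\nu_R$ and $\nu[L']=\nu_G$. If $f$ is Lipschitz, the integrand is $\beta$-H\"older. So $\nu[L]$ is a $\beta$-H\"older function of $L$ for the Wasserstein distance $W_1$.

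\emph{Step one: bounds on the mass.} Let $F(x)=\min(|x|^\beta,1)$. By Lemma \ref{le:limit} with $\nu=0$, there is $b'>0$ such that $\bE_1F(R_{11})\ge b'$ whenever $|\nu_G|\le2a_0$, provided that $a_0$ and $\kappa$ are small. Take $2a_0<b'$. As $L(F)\le|\nu[L]|$, Lemma \ref{le:delete}(ii) applies to $\cB=\{|\nu[L]|\le a_0\}$.

Next let $F(x)=|x|^\beta$. By \eqref{eq:apriori}, $\bE_1F(R_{11})\le b$ whenever $|\nu_G|\ge1$, for some constant $b\ge1$. So Lemma \ref{le:delete}(i) applies to $\cB=\{|\nu[L]|\ge a_1\}$ with $a_1=b+2$. Hence $\nu_R$ lies in the compact set $\cM=\{a_0\le|\nu|\le a_1\}$ with the required probability.

\emph{Step two: the equation.} We consider two kinds of pairs $(F,\Phi)$:
$$F(x)=|x|^\beta f(\arg x),\qquad\Phi(z,\nu)=T_z\nu(f),$$
with $f\ge0$ Lipschitz, and
$$F(x)=\Im x,\qquad\Phi(z,\nu)=\Re\varphi_{1,z}(y(\nu)).$$
Suppose that $z\to z_0$, $\kappa\to0$ and $\nu_G\to\nu\ne0$. Then $\bE_1F(R_{11})\to\Phi(z_0,\nu)$. In the first case this follows from Lemma \ref{le:limit} and \eqref{eq:apriori}. In the second it follows from Lemma \ref{le:limit}, \eqref{eq:gamma} and the domination \eqref{eq:env}.

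By compactness, there is $\rho>0$ such that $|\bE_1F(R_{11})-\Phi(z,\nu_0)|\le\delta$ whenever $\nu_0\in\cM$, $\dd(\nu_G,\nu_0)\le2\rho$ and $\kappa\le\rho$. We also require that $\Phi(z,\cdot)$ varies by at most $\delta$ on the balls of radius $\rho$ centered in $\cM$. Since $L(F)$ is uniformly continuous for $W_1$, Lemma \ref{le:delete} applies to the two sets
$$\cB_\pm=\big\{L:\ \dd(\nu[L],\nu_0)\le\rho,\ \pm\big(L(F)-\Phi(z,\nu_0)\big)\ge3\delta\big\}.$$
Cover $\cM$ by finitely many such balls. We obtain $|L(F)-\Phi(z,\nu_R)|\le4\delta$ with the required probability.

Finitely many functions $f$ suffice to control $\dd(\nu_R,T_z\nu_R)$ up to $O(\delta)$. This controls $|y(\nu_R)-\varphi_z(y(\nu_R))|$, and hence $|y(\nu_R)-y(z)|$ by Lemma \ref{le:unique} and compactness. The choice $F=\Im$ then controls $\Im g_{\mu_A}(z)=L(F)$. As $\delta$ is arbitrary, the proof is complete.
\end{proof}

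\subsection{Proof of Theorem \ref{th:law}}

Let $E$ be the left endpoint of $I$. Let $\tilde\mu_A$ and $\tilde\mu_\alpha$ be the images of $\mu_A/|I|$ and $\mu_\alpha/|I|$ under $x\mapsto(x-E)/|I|$. For the Poisson kernel $P_w(x)=\Im(x-w)^{-1}$, we have $\tilde\mu_A(P_w)=\Im g_{\mu_A}(E+|I|w)$, and likewise for $\mu_\alpha$.

Choose continuous compactly supported functions $f_-\le\ind_{(0,1)}\le\ind_{[0,1]}\le f_+$ with $\int(f_+-f_-)\le\delta$. By Lemma \ref{le:poisson}, each of them is within $\delta P_i$ of a finite linear combination of kernels $P_w$, which does not depend on $I$. Apply Proposition \ref{prop:fix} at the finitely many points $E+|I|w$ and at $E+i|I|$. Since $f_\alpha$ and $g_{\mu_\alpha}$ are locally bounded, we get $|\mu_A(I)-\mu_\alpha(I)|\le C_K\delta|I|$ with probability at least $1-Ce^{-cn|I|}$. \qed

\section{Delocalization of eigenvectors}\label{sec:deloc}

For signs $\sigma,\sigma'\in\{+,-\}$ and $0<s\le1$, define
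\begin{equation}\label{eq:M}
M_{\sigma'\sigma}(s)=\beta\int_0^\infty\!\!\int_0^\infty p_E(-\sigma u-\sigma'v)\,u^{-\frac{s+\alpha}2}\,v^{\frac{s-\alpha}2-1}\,du\,dv .
\end{equation}
The matrix $M(1)$ is symmetric. By Lemma \ref{le:Lambda}, its largest eigenvalue is $\Lambda_\alpha(E)$ if $\alpha<1$, and $M_{++}(1)=\infty$ if $\alpha\ge1$. In this section $K\subset\{\Lambda_\alpha>1\}$ is compact, and
$$J(\nu)=\int(\sin\theta)^\beta\,\nu(d\theta),\qquad\text{so that}\quad J(\nu_R)=\frac1n\sum_k(\Im R_{kk})^\beta .$$

\subsection{Instability of the real solution}

\begin{lemma}[A gap in the set of solutions]\label{le:gap}
There are $\eta_0,\delta_0>0$ such that if $z\in K+i[0,\eta_0]$ and $T_z\nu=\nu\ne0$, then $J(\nu)=0$ or $J(\nu)>\delta_0$.
\end{lemma}

\begin{proof}
Otherwise there are $z_m\to E\in K$ and fixed points $\nu_m$ of $T_{z_m}$ with $0<J(\nu_m)\to0$. Since $y(\nu_m)=y(z_m)\to y(E)$, we have $\nu_m\to\nu_E$.

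\emph{Step one: a test function.} Restrict the integral defining $M(1)$ to $u,v\in(1/N,N)$. For large $N$, the resulting matrix has largest eigenvalue greater than $1$. On $L^2(\{+,-\}\times[0,\ell])$, with functions extended by zero, consider the operator
$$h\mapsto\beta\sum_\sigma\iint_{(1/N,N)^2}p_E(-\sigma u-\sigma'v)\,(uv)^{-\frac12-\beta}\,h\Big(\sigma,x'+\log\frac vu\Big)\,du\,dv ,$$
the right side being a function of $(\sigma',x')$. Exchanging $u$ and $v$ shows that it is symmetric. Its kernel is continuous, non-negative, and positive near $x=x'$. Testing on functions of $\sigma$ alone shows that its top eigenvalue $\Lambda'$ exceeds $1$ when $\ell$ is large. It has a corresponding eigenfunction $h$ which is continuous and positive on $\{+,-\}\times[0,\ell]$.

Let $\phi(\sigma,\xi)=\xi^{1/2}h(\sigma,\log\xi)$ for $1<\xi<e^\ell$, and $\phi=0$ otherwise. For $\xi'\in[1,e^\ell]$, the eigenvalue equation reads
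\begin{equation}\label{eq:eigen}
\beta\sum_\sigma\iint_{(1/N,N)^2}\frac{p_E(-\sigma u-\sigma'v)}{u^{\beta}\,v^{1+\beta}}\,\phi\Big(\sigma,\frac{\xi'v}u\Big)\,du\,dv=\Lambda'\,\xi'^{1/2}\,h(\sigma',\log\xi').
\end{equation}

\emph{Step two: the scale.} Put $\e_m=(\Im z_m+J(\nu_m)^{1/\beta})^{1/2}$ and
$$\phi_m(\theta)=\phi\big(\operatorname{sgn}\cos\theta,\ \e_m^{-1}\sin\theta\big).$$
As $\Im\Sigma_{\nu_m}$ has the law of $J(\nu_m)^{1/\beta}S$, we have $\Im(z_m+\Sigma_{\nu_m})/\e_m\to0$ in probability. Also $\nu_m(\sin\theta\ge\e_m)\le\e_m^\beta\to0$.

For large $m$, therefore, $\nu_m$ charges both components of $\{\sin\theta<\e_m\}$. It also charges $(0,\pi)$. The support of $\Sigma_{\nu_m}$ is the closed convex cone generated by the directions in the support of $\nu_m$. So it contains every direction with $\sin\theta\ge\e_m$. Since $\nu_m=T_{z_m}\nu_m$, it follows that $\nu_m(\phi_m)>0$.

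\emph{Step three: growth.} Call an atom $(v,\theta)$ of $\Sigma_{\nu_m}$ special if $1/N<v<N$ and $\phi_m(\theta)>0$. The expected number of special atoms tends to $0$. Let $\Sigma'$ be the sum of the other atoms. Keeping only the event that there is exactly one special atom, we get
$$\nu_m(\phi_m)\ge(1-o(1))\int_{\{\phi_m>0\}}\nu_m(d\theta)\int_{1/N}^N\beta v^{-1-\beta}\,\bE\big[|r'|^\beta\phi_m(\arg r')\big]\,dv ,$$
where $r'=-(z_m+\Sigma'+ve^{i\theta})^{-1}$.

Take any sequence $\theta=\theta_m$ with $\operatorname{sgn}\cos\theta_m=\sigma'$ and $\e_m^{-1}\sin\theta_m\to\xi'\in[1,e^\ell]$. In law, $r'$ converges to $-(E+\Sigma_{\nu_E}+\sigma'v)^{-1}$, which we write as $\sigma/u$ with $u>0$. Jointly, $\e_m^{-1}\sin\arg r'$ converges to $\xi'v/u$. By Fatou's lemma, the lower limit of the inner integral is at least the left side of \eqref{eq:eigen}. By compactness, the inner integral is at least $(\Lambda'-o(1))\phi_m(\theta)$, uniformly on $\{\phi_m>0\}$. Thus $\nu_m(\phi_m)\ge(\Lambda'-o(1))\nu_m(\phi_m)$, a contradiction.
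\end{proof}

\subsection{Proof of Theorem \ref{th:deloc}}

\begin{proposition}[Bound on the diagonal of the resolvent]\label{prop:sup}
If $\Re z\in K$ and \eqref{eq:restr} holds, then $\max_k|R_{kk}|\le(\log n)^{4/\beta}$ with probability at least $1-Ce^{-c(\log n)^2}$.
\end{proposition}

\begin{proof}
We may assume $\eta\le\eta_0$. A fixed point of $T_z$ with $\Im z>0$ has $J>0$. By Lemma \ref{le:gap} and compactness, there is $\delta>0$ with the following property. If $z\in K+i[0,\eta_0]$, $a_0\le|\nu|\le a_1$ and $\dd(\nu,T_z\nu)\le\delta$, then $J(\nu)\notin[\delta_0/2,\delta_0]$; if moreover $\Im z\ge\eta_0/2$, then $J(\nu)>\delta_0$.

Apply Proposition \ref{prop:fix} at all the points $\Re z+i2^j\eta$ with $2^j\eta\le\eta_0$. When the imaginary part is halved, each $\Im R_{kk}$ is at worst halved, and so is $J(\nu_R)$. So $J(\nu_R)$ cannot cross the gap. Descending induction on $j$ gives $J(\nu_R)>\delta_0$ at $z$, with probability at least $1-Ce^{-cn\eta}$.

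On this event, \eqref{eq:W1} shows that $H=\Im G$ satisfies $\frac1n\sum_kH_{kk}^\beta\ge\delta_0/2$ for large $n$. Apply Lemma \ref{le:select} and \eqref{eq:det} to $iH$, with $m=\lceil(\log n)^2\rceil$, $x=(\log n)^{-4/\beta}$ and $t=1/x$. The hypotheses hold by \eqref{eq:restr}. Markov's inequality for $\exp(-tY^THY)$ gives
$$\bP_1(Y^THY\le x)\le\bP_1(\omega<x)+e\,2^{-m/4}\le Ce^{-c(\log n)^2}.$$
Finally $|R_{11}|\le1/(Y^THY)$ by \eqref{eq:schur}, and we take a union bound over $k$.
\end{proof}

If $|\lambda_j-\Re z|\le\eta$, then $v_j(k)^2\le2\eta\Im R_{kk}(z)$. Theorem \ref{th:deloc} follows by taking $\eta=(\log n)^{10/\beta}/n$ and letting $\Re z$ range over an $\eta$-net of $K$. \qed

\subsection{Proof of Theorem \ref{th:stat}(i)}

We use the following result of Landon, Sosoe and Yau \cite[Theorem 2.2]{LSY}. Let $V$ be deterministic and real symmetric, with $\|V\|\le n^C$. Let $W$ be a GOE matrix with entry variances $(1+\ind_{j=k})/n$. Suppose that for some $\delta>0$,
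$$n^{\delta-1}\le\eta_*\le n^{-\delta},\qquad\ell_*\le n^{-\delta},\qquad n^\delta\eta_*\le t\le n^{-\delta}\ell_*^2,$$
and that $c\le\Im g_{\mu_V}(x+i\eta)\le C$ for $|x-E|\le\ell_*$ and $\eta_*\le\eta\le10$. Let $\rho_t$ be the density of the free convolution of $\mu_V$ with the semicircle law of variance $t$. Then the correlation functions of $V+\sqrt tW$ at $E$, rescaled by $n\rho_t(E)$, converge vaguely to those of the GOE bulk process of intensity one. This process is determined by its correlation functions, so the convergence also holds in law.

\emph{Step one: the Gaussian divisible matrix.} In law, $A^{0,1}=V+\sqrt{t_n}W$ with $V=A^{0,0}$ independent of $W$. Take $\eta_*=n^{\beta/2-1}$ and $\ell_*=n^{-(1-\beta)/4}$. Apply Proposition \ref{prop:fix} to $V$ on a net of polynomial size. It shows that $\Im g_{\mu_V}-\Im g_{\mu_\alpha}\to0$ in probability, uniformly on the above domain. Also $\|V\|\le n^C$ with probability tending to one. So the hypotheses hold with $t=t_n$.

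By \cite{Bi}, $\pi\rho_t(E)=\Im g_{\mu_V}(w)$ for a point $w\in\bar\bC_+$ such that
$$w=E+t\,g_{\mu_V}(w),\qquad t\int|x-w|^{-2}\mu_V(dx)\le1.$$
The Cauchy--Schwarz inequality gives $|w-E|\le\sqrt t$. Moreover $\Im w\ge\eta_*$, for otherwise $1\ge t\,\Im g_{\mu_V}(\Re w+i\eta_*)/\eta_*\to\infty$. Hence $\rho_t(E)\to f_\alpha(E)$ in probability, and the theorem holds for $A^{0,1}$.

\emph{Step two: comparison.} Let $H_\tau=A^{\tau,1-\tau}$, so that $H_1=A$. Fix $w_1,\dots,w_m\in\bC_+$ and a smooth function $F$, bounded together with its derivatives. Put $z_j=E+w_j/n$ and
$$\Phi(H)=F\big(\Im g_{\mu_H}(z_1),\dots,\Im g_{\mu_H}(z_m)\big).$$
Let $R$ now denote the resolvent of $H_\tau$. Bound $|x-z|^{-1}$ by a constant plus a dyadic sum of Poisson kernels, and use the Cauchy--Schwarz inequality. This gives
$$\max_{a,b}|R_{ab}(z)|\le1+C\max_a\sum_{k\ge0:\ 2^k\eta\le2}\Im R_{aa}(\Re z+i2^k\eta).$$
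The function $\eta\mapsto\eta\Im R_{aa}$ is increasing. So Proposition \ref{prop:sup}, applied on a compact neighborhood of $E$, gives $\max_{a,b,j}|R_{ab}(z_j)|\le(\log n)^C$ with probability at least $1-Ce^{-c(\log n)^2}$.

Let $e_{ab}$ be the symmetric matrix with ones at $(a,b)$ and $(b,a)$, and let $\partial_{ab}$ be the derivative in this direction. By the resolvent expansion, the same bound holds for $H_\tau+xe_{ab}$ when $|x|\le n^{-1/4}$. Each derivative of $g_{\mu_H}(z_j)$ is a finite sum of products of entries of $R$ and one entry of $R^2/n$. By the Ward identity, such an entry is at most $C\max_a|R_{aa}|$. Hence $|\partial_{ab}^k\Phi|\le(\log n)^C$ for $k\le4$ at these matrices, while $|\partial_{ab}^k\Phi|\le n^C$ always.

With $g$ an independent standard Gaussian,
\begin{multline*}
\frac d{d\tau}\bE\Phi(H_\tau)=\sum_{a\le b}\bE\Big[\frac1n\int_0^{1/n}\big(\Phi(H_\tau+\sqrt u\,g\,e_{ab})-\Phi(H_\tau)\big)\Pi(du)\\
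-(1+\ind_{a=b})\frac{t_n}{2n}\,\partial_{ab}^2\Phi(H_\tau)\Big].
\end{multline*}
Expand to order four. The odd terms vanish, and the second order terms cancel for $a\ne b$. The diagonal terms and the remainders contribute $O(t_n(\log n)^C)$, since $\int_0^{1/n}u^2\Pi(du)\le t_n/n$. Thus $\bE\Phi(A)-\bE\Phi(A^{0,1})\to0$.

Now $\Xi_n(P_w)=\Im g_{\mu_A}(E+w/n)$. The variable $\Xi_n(P_i)$ is tight, by Proposition \ref{prop:fix} and the bound $\Xi_n(P_i)\le N\Im g_{\mu_A}(E+iN/n)$ for $N\ge1$. By the comparison, its analogue for $A^{0,1}$ is tight too. Lemma \ref{le:poisson} then extends the comparison to all continuous test functions with compact support. \qed

\section{Localization of eigenvectors}\label{sec:loc}

In this section $\alpha<1$, and we fix $E_0$ with $\Lambda_\alpha(E_0)<1$. By Lemma \ref{le:Lambda} we can choose $s\in(\max(\alpha,2/3),1)$ such that the Perron eigenvalue $\Lambda_s$ of $M(s)$ at $E_0$ is less than $1$. Let $c_\pm>0$ satisfy $\sum_\sigma M_{\sigma'\sigma}(s)c_\sigma=\Lambda_sc_{\sigma'}$, and put
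$$\gamma=\frac{s+\alpha}2,\qquad\gamma'=\frac{s-\alpha}2 .$$

\subsection{A harmonic weight}

For $0<|q|<1$, let
$$U_q(\rho e^{i\theta})=\rho^q\,\frac{c_+\sin(q(\pi-\theta))+c_-\sin(q\theta)}{\sin(q\pi)}.$$
This is the only harmonic function on $\bC_+$ which is homogeneous of degree $q$ and has boundary values $c_\pm|x|^q$. It is comparable to $\rho^q$. Its angular part is even in $q$, and it increases with $|q|$ because $x\cot x$ decreases on $(0,\pi)$. Since $\gamma'<\gamma$ and $\gamma-s=-\gamma'$, we obtain
\begin{equation}\label{eq:weight}
U_{-\gamma'}(x)\le\chi(x):=|x|^{-s}U_\gamma(x).
\end{equation}

\begin{lemma}[Exact eigenfunction]\label{le:harm}
For every $\nu$ with $y(\nu)=y(E_0)$ and every $\zeta\in\bar\bC_+\setminus\{0\}$,
$$\beta\int_0^\infty v^{\gamma'-1}\,\bE\,U_\gamma\big(-(E_0+\Sigma_\nu+v\zeta)^{-1}\big)\,dv=\Lambda_s\,U_{-\gamma'}(\zeta).$$
\end{lemma}

\begin{proof}
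We have $U_\gamma(x)=\Re(b(-ix)^\gamma)$ for some $b\in\bC$. By \eqref{eq:moment}, the expectation equals $\Re(b\,\varphi_{\gamma,E_0+v\zeta}(y(E_0)))$. So it does not depend on $\nu$, and we may take $\nu=\nu_{E_0}$. By \eqref{eq:entire} it is $O((1+v|\zeta|)^{-\gamma})$. The integral therefore converges. As a function of $\zeta$ it is continuous on $\bar\bC_+\setminus\{0\}$, harmonic on $\bC_+$, and homogeneous of degree $-\gamma'$. At $\zeta=\sigma'\in\{\pm1\}$ it equals $\sum_\sigma M_{\sigma'\sigma}(s)c_\sigma=\Lambda_sc_{\sigma'}$, by \eqref{eq:M}.
\end{proof}

\begin{lemma}[One step contraction]\label{le:step}
There is $\delta_1>0$ such that, if $|z-E_0|$, $\kappa$ and $|y(\nu_G)-y(E_0)|$ are at most $\delta_1$, then for every $k$,
\begin{align}
n\,\bE_1\big[|Y_k|^s|R_{11}|^q\big]&\le C_q\,d_k^{-\gamma'}\qquad(\gamma\le q<1),\label{eq:stepa}\\
n\,\bE_1\big[|Y_k|^sU_\gamma(R_{11})\big]&\le\tfrac12(1+\Lambda_s)\,\chi(G_{kk}).\label{eq:stepb}
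\end{align}
\end{lemma}

\begin{proof}
The density of a positive $\beta$-stable law is bounded by a multiple of its L\'evy density, and is equivalent to it at infinity. Since $d_k\le n\ll n^{1/\beta}$, the change of variable $S_k=v/d_k$ gives, for $F\ge0$,
\begin{multline}\label{eq:change}
n\,\bE_1\big[|Y_k|^sF(R_{11})\big]\\
=\frac{\beta\,d_k^{-\gamma'}}{m_\alpha}\int_0^\infty v^{\gamma'-1}\psi(v)\,\bE_1\big[|g_k|^sF(R_{11})\,\big|\,S_kd_k=v\big]\,dv .
\end{multline}
Here $\psi$ is bounded, and $\psi(v)\to1$ for each $v$ as $n\to\infty$, uniformly in $G$ and $k$.

Apply Lemma \ref{le:select} with $m=3$ to the indices other than $k$. Then $\omega$ is independent of $S_k$, $\sv_3\ge\omega/2$ and $\sv_1\ge v$. The product in \eqref{eq:det} is thus at most $(1+t^2v^2)^{-1/4}(1+t^2\omega^2)^{-1/2}$. Put $b=\min(\gamma,1/2)$; note that $b>\gamma'$. Bound the first factor by $1$ or by $(tv)^{-b}$, and use \eqref{eq:gamma}. We obtain
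$$\bE_1\big[|R_{11}|^{q'}\,\big|\,S_kd_k=v\big]\le C(1+v)^{-b}\qquad(\gamma<q'<1).$$
Take $q'=qp$ with $p>1$ so close to $1$ that $q'<1$ and $b/p>\gamma'$. By H\"older's inequality, for $F(x)=|x|^q$ the integrand in \eqref{eq:change} is at most $Cv^{\gamma'-1}(1+v)^{-b/p}$. This is integrable, which proves \eqref{eq:stepa}.

For \eqref{eq:stepb}, by compactness it is enough to consider a sequence along which
$$z\to E_0,\quad\kappa\to0,\quad\nu_G\to\nu\ \text{ with }y(\nu)=y(E_0),\quad G_{kk}/d_k\to\zeta .$$
Fix $v$ and condition on $S_kd_k=v$. Then
$$Q=vg_k^2\,\frac{G_{kk}}{d_k}+2Y_k\sum_{l\ne k}G_{kl}Y_l+Q',$$
where $Q'$ does not involve the index $k$. By Lemma \ref{le:limit}, $Q'\to\Sigma_\nu$ in law. On the event that $S_l\le N$ for all $l\ne k$, the middle term has second moment at most $C_Nv\kappa$, by \eqref{eq:trunc} and \eqref{eq:ward}. So it tends to $0$ in probability.

The bounds above give uniform integrability for each $v$, and domination in $v$. Hence $d_k^{\gamma'}$ times the left side of \eqref{eq:stepb} converges to
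$$\frac\beta{m_\alpha}\int_0^\infty v^{\gamma'-1}\,\bE\Big[|g|^s\,U_\gamma\big(-(E_0+\Sigma_\nu+vg^2\zeta)^{-1}\big)\Big]dv .$$
Taking $vg^2$ as the new variable produces the factor $\bE|g|^{s-2\gamma'}=m_\alpha$. By Lemma \ref{le:harm} and \eqref{eq:weight}, the limit is at most $\Lambda_s\chi(\zeta)$.
\end{proof}

\subsection{Fractional moments}

Put $h_k=(\sum_j|G_{kj}|^s)^{1/s}$. The minor $B$ has the law of $\varrho A_{n-1}$, where $A_{n-1}$ is our matrix in dimension $n-1$ and $\varrho=(1-1/n)^{1/\alpha}$. So, after shrinking the neighborhood $\cU$ below, the next two statements hold for $B$ as well as for $A$.

\begin{proposition}[Fractional moments of the resolvent]\label{prop:frac}
There is a neighborhood $\cU$ of $E_0$ in $\bR$ such that the following holds. Let $s\le q<1$ and $0<\e<1/2$. For large $n$, $\Re z\in\cU$ and $n^{\e-1}\le\eta\le n^{-\e}$,
$$\bE\Big[|R_{11}|^{q-s}\sum_j|R_{1j}|^s\Big]\le C_q .$$
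\end{proposition}

\begin{proof}
By \eqref{eq:schur} and $s<1$,
\begin{equation}\label{eq:sub}
\sum_j|R_{1j}|^s\le|R_{11}|^s\Big(1+\sum_k|Y_k|^sh_k^s\Big).
\end{equation}
Let $\Theta_n(z)=\bE[\chi(R_{11})\sum_j|R_{1j}|^s]$. As $|R_{1j}|^2\le|R_{11}|/\eta$, the variable under this expectation is at most $Cn\eta^{-\gamma}\le Cn^2$.

If $\cU$ is small, Proposition \ref{prop:fix} and \eqref{eq:W1} show that the hypotheses of Lemma \ref{le:step} fail with probability at most $Ce^{-cn^\e}$. Multiply \eqref{eq:sub} by $\chi(R_{11})$, and use \eqref{eq:apriori} and \eqref{eq:stepb}. We get
$$\Theta_n(z)\le C+\frac{1+\Lambda_s}2\,\bE\,\frac1n\sum_k\chi(G_{kk})h_k^s\le C+\Lambda'\,\Theta_{n-1}(z/\varrho),$$
with a constant $\Lambda'<1$, for large $n$. Iterate this $\lceil(\log n)^2\rceil$ times. The spectral parameter is multiplied by $1+o(1)$ only, and the last term is bounded by $Cn^2\Lambda'^{(\log n)^2}$. After shrinking $\cU$, we obtain $\Theta_n(z)\le C$.

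The same bound holds for the minor, so that $\bE\frac1n\sum_kd_k^{-\gamma'}h_k^s\le C$. Multiply \eqref{eq:sub} by $|R_{11}|^{q-s}$ and use \eqref{eq:apriori} and \eqref{eq:stepa} to conclude.
\end{proof}

\begin{corollary}[Spectral projections]\label{cor:proj}
Let $0<\e<1-s$ and $x\in\cU$. For large $n$, the spectral projection $P$ of $A$ on $[x-n^{\e-1},x+n^{\e-1}]$ satisfies
$$\bE\sum_kP_{kk}^{s/2}\le Cn^{2\e}.$$
\end{corollary}

\begin{proof}
Let $\eta=n^{\e-1}$, $z=x+i\eta$ and $q=1-\e$. From $P=(A-z)PR$ we get $\|Pe_l\|\le2\eta\sum_k|R_{kl}|\,\|Pe_k\|$. Also $\|Pe_k\|^2=P_{kk}\le\min(1,2\eta|R_{kk}|)$, and $0<q-s\le s/2$. Therefore
$$\sum_lP_{ll}^{s/2}\le(2\eta)^q\sum_k|R_{kk}|^{q-s}\sum_l|R_{kl}|^s .$$
By Proposition \ref{prop:frac}, the expectation is at most $Cn\eta^q\le Cn^{2\e}$.
\end{proof}

Since $s<1$, this says that a typical coordinate of an eigenvector is much smaller than the level spacing. This gain lets us pass below the scale $1/n$.

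\subsection{The microscopic scale}

Fix $\delta>0$ with $(1-3\delta)/s>1+10\delta$, and put $\e=\alpha\delta(1-s)/20$. Let $E_n\to E$, with $E$ interior to $\cU$. For a fixed $\ell\ge1$, set
$$\eta=n^{\e-1},\qquad z=E_n+i\eta,\qquad I=[E_n-\ell/n,\,E_n+\ell/n].$$
From now on $G$, $d_k$ and $h_k$ refer to this $z$. Let $P$ be the spectral projection of $B$ on $\mathcal J=[E_n-n^{\delta-1},E_n+n^{\delta-1}]$. By Proposition \ref{prop:fix}, we can choose $\delta_n\to0$ so that $|y(\nu_G)-y(E)|\le\delta_n$ fails with probability $O(n^{-10})$. Consider the event, determined by $B$,
$$\Omega=\Big\{|y(\nu_G)-y(E)|\le\delta_n,\quad\frac1n\sum_kh_k^s\le n^{3\e},\quad\sum_kP_{kk}^{s/2}\le n^{3\delta}\Big\}.$$
Proposition \ref{prop:frac} and Corollary \ref{cor:proj} give $\bE h_k^s\le C$ and $\bP(\Omega^c)\le Cn^{-3\e}$. On $\Omega$, the matrix $B$ has at most $n^{3\delta}$ eigenvalues in $\mathcal J$.

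As $\alpha<1$, subadditivity gives, for constants $x_k\ge0$,
\begin{equation}\label{eq:tail}
\bE\min\Big(1,\sum_kx_k\big(\sqrt{S_k}+|Y_k|\big)\Big)\le\frac Cn\sum_kx_k^\alpha .
\end{equation}

\begin{lemma}[Below the level spacing]\label{le:micro}
On $\Omega$ there is a variable $\omega$, determined by $B$ and $\cS$, with $\bE_1\omega^{-2}\le C$ and the following property. If $|\Re z'-E_n|\le\eta$ and $n^{-3/2}\le\Im z'\le\eta$, then for every $k$,
$$\bE_1\big[(1+g_k^2)\Im R_{11}(z')\,\big|\,\cS\big]\le C/\omega .$$
Moreover $\bE_1\Im R_{11}(z')\to\pi f_\alpha(E)$, uniformly in such $z'$ and on $\Omega$.
\end{lemma}

\begin{proof}
Let $G'=(B-z')^{-1}$. Then $G'-G=(z'-z)\,G\,[(B-z)G']\,G$, and the bracket has norm at most $C\eta n^{3/2}$. So for real vectors $u,u'$,
\begin{equation}\label{eq:pert}
|u^T(G'-G)u'|\le Cn^{2\e-1/2}\,\|Gu\|_2\,\|Gu'\|_2 .
\end{equation}
Let $\cG=\{k:d_k\ge c,\ h_k\le n^{1/8}\}$, with $c>0$ small. Since $d_k\le h_k$, on $\Omega$ we have
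$$\frac1n\sum_{k\notin\cG}d_k^\beta\le c^\beta+n^{3\e-(s-\beta)/8}\le\frac{|\nu_G|}2 .$$
Apply Lemma \ref{le:select} to $G$ and $\cG$, with $m=3$. As $\|Ge_k\|_2\le h_k$, \eqref{eq:pert} shows that the entries of $G'-G$ indexed by $\cG$ are $o(1)$. In the proof of that lemma, the matrix $O$ for $G'$ therefore has norm at most $3/4$. So the third singular value of $DG'D$ is at least $\omega/4$. Now \eqref{eq:det} and \eqref{eq:gamma} give the first claim. They also show that \eqref{eq:env} holds at $z'$.

We have $\|GY\|_2\le\sum_kh_k|Y_k|$. By \eqref{eq:tail}, this is at most $n^{1/8}$ with conditional probability tending to one. So $Y^TG'Y-Q\to0$ in probability, by \eqref{eq:pert}. The second claim follows from Lemma \ref{le:limit}, \eqref{eq:char} and dominated convergence in \eqref{eq:gamma}.
\end{proof}

Let $\mu_1=\sum_jv_j(1)^2\delta_{\lambda_j}$. For an interval $I'$ with center $x$, we have
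\begin{equation}\label{eq:interval}
\mu_1(I')\le|I'|\,\Im R_{11}(x+i|I'|/2).
\end{equation}
Lemma \ref{le:micro} at the points $E_n+w/n$ and Lemma \ref{le:poisson} show that, for continuous $f$ with compact support,
\begin{equation}\label{eq:intensity}
n\,\bE_1\int f(n(x-E_n))\,\mu_1(dx)\to f_\alpha(E)\int f\qquad\text{uniformly on }\Omega .
\end{equation}
We introduce a measure $\hat\bP$ on pairs made of a matrix and an index $j$:
$$\hat\bE\,\Phi=n\,\bE\sum_{j:\lambda_j\in I}v_j(1)^2\,\Phi(j).$$
If $\Phi$ is invariant under permutations of the coordinates, then $\hat\bE\,\Phi=\bE\sum_{\lambda_j\in I}\Phi(j)$.

\begin{lemma}[A typical eigenvalue]\label{le:palm}
The total mass of $\hat\bP$ is at most $C\ell+o(1)$. Outside a set of $\hat\bP$-measure $o(1)$, the event $\Omega$ holds and
$$\|PY\|_2\le n^{-1-8\delta},\qquad\operatorname{dist}(\lambda_j,\operatorname{sp}B)\ge n^{-1-4\delta},\qquad\sum_k|v_j(k)|^s\le n^{5\e}.$$
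The first of these bounds also holds with $\bP$-probability tending to one.
\end{lemma}

\begin{proof}
Let $\mathcal E$ be an event determined by $B$ and $\cS$. We have $\mu_1(I)\le2\eta\Im R_{11}(z)$. When $|y(\nu_G)-y(E)|\le\delta_n$, Lemma \ref{le:select} and \eqref{eq:det} bound $\bE_1[\Im R_{11}(z)\,|\,\cS]$ by a variable with bounded second moment. By the Cauchy--Schwarz inequality,
$$\hat\bP(\mathcal E)\le Cn^\e\,\bP(\mathcal E)^{1/2}+o(1).$$
So such events are negligible if their probability is $O(n^{-3\e})$. This applies to $\Omega^c$. The bound on the mass then follows from \eqref{eq:interval} and Lemma \ref{le:micro}.

On $\Omega$, Jensen's inequality gives $\frac1n\sum_kP_{kk}^{\alpha/2}\le n^{-\alpha(1+10\delta)}$. By \eqref{eq:tail}, the event $\sum_k\sqrt{S_kP_{kk}}>n^{-1-9\delta}$ has conditional probability $O(n^{-\alpha\delta})$, so it is negligible. The event $\max_k|g_k|>n^\delta$ is negligible because $\hat\bP\le n\bP$. As $\|PY\|_2\le\sum_k|g_k|\sqrt{S_kP_{kk}}$, the first bound follows, under both measures.

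On $\Omega$, the second bound can fail only if $\lambda_j$ lies in one of at most $n^{3\delta}$ intervals of length $2n^{-1-4\delta}$, which are determined by $B$. By \eqref{eq:interval} and Lemma \ref{le:micro}, this has $\hat\bP$-measure $O(n^{-\delta})$.

The third bound is invariant under permutations. By Corollary \ref{cor:proj}, it holds for all $\lambda_j\in I$ with probability $1-O(n^{-3\e})$. By Theorem \ref{th:law}, $I$ contains at most $Cn^\e$ eigenvalues with probability at least $1-Ce^{-cn^\e}$. So it fails on a set of $\hat\bP$-measure $o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:loc}}

Take $\ell=1$ and work on the good set of Lemma \ref{le:palm}. Write $\lambda=\lambda_j$ and $v=v_j=(v(1),v')$. The eigenvalue equation $(B-\lambda)v'=-v(1)Y$ gives
$$\|Pv'\|_2\le\frac{\|PY\|_2}{\operatorname{dist}(\lambda,\operatorname{sp}B)}\le n^{-4\delta},\qquad v'+v(1)GY=(\lambda-z)Gv'.$$
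Since $|\lambda-z|\le2\eta$, $\|G\|\le1/\eta$ and $\|G(1-P)\|\le n^{1-\delta}$, it follows that
$$\|v'+v(1)GY\|_2\le2n^{-4\delta}+2n^{\e-\delta}.$$
At most $n^\delta$ coordinates of $v$ exceed $n^{-\delta/2}$ in modulus. By the Cauchy--Schwarz inequality, they contribute at most $1+\|GY\|_1+4n^{\e-\delta/2}$ to $\|v\|_1$. The other coordinates contribute at most $n^{5\e-\delta(1-s)/2}$. So for large $n$,
$$\|v\|_1\le2+\|GY\|_1 .$$

Put $x_k=h_k\sqrt{S_k}$ and $\bar x=\sum_kx_k$. Then $\|GY\|_1^2\le\bar x\sum_kx_kg_k^2$. By \eqref{eq:interval}, Lemma \ref{le:micro}, the Cauchy--Schwarz inequality and \eqref{eq:tail},
\begin{align*}
\hat\bP(\Omega,\ \|GY\|_1>T)&\le C\,\bE\big[\ind_\Omega\,\omega^{-1}\min(1,\bar x^2/T^2)\big]\\
&\le C\big(\bE\min(1,\bar x/T)\big)^{1/2}\le CT^{-\alpha/2}.
\end{align*}
The event $\|v_j\|_1>T$ is invariant under permutations. Hence
$$\limsup_n\bE\,\#\{j:\lambda_j\in I,\ \|v_j\|_1>T\}\le CT^{-\alpha/2},$$
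where $C$ depends only on $\alpha$ and $E_0$. This holds for every sequence $E_n$ converging in the interior of $\cU$. By compactness, it holds uniformly over centers in $K$. It remains to cover $I_n$ by at most $2n|I_n|$ such windows. \qed

\subsection{Proof of Theorem \ref{th:stat}(ii)}

Let $f\ge0$ be Lipschitz and supported in $[-\ell,\ell]$. Put $f_n(x)=f(n(x-E_n))$, $Z=\operatorname{tr}f_n(A)$ and $Z'=\operatorname{tr}f_n(B)$.

\emph{Step one: removing a row.} Let $\tilde A$ be obtained from $A$ by replacing $Y$ with $(1-P)Y$. Then $\|A-\tilde A\|=\|PY\|_2$. The range of $P$ is invariant under $\tilde A$, which acts there as $B$. On the orthogonal complement, $\tilde A$ has a compression of codimension one with no eigenvalue in $\mathcal J$. By interlacing, the eigenvalues of $\tilde A$ in $\mathcal J$ are those of $B$ and at most one more, say $\tilde\lambda$. On $\Omega\cap\{\|PY\|_2\le n^{-1-8\delta}\}$, Weyl's inequality gives
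\begin{equation}\label{eq:match}
Z=Z'+f_n(\tilde\lambda)+O(n^{-5\delta}),
\end{equation}
where the middle term is absent if $\tilde\lambda$ does not exist.

On the good set of Lemma \ref{le:palm}, $\lambda_j$ is within $n^{-1-8\delta}$ of an eigenvalue of $\tilde A$. That eigenvalue is not in $\operatorname{sp}B$, so it is $\tilde\lambda$. Thus, outside a set of $\hat\bP$-measure $o(1)$,
\begin{equation}\label{eq:palm}
Z=Z'+f_n(\lambda_j)+o(1).
\end{equation}

Under $\bP$, on the other hand, we claim that $\bE|Z-Z'|\to0$. By \eqref{eq:intensity} and Lemma \ref{le:palm}, $\bE Z=\hat\bE f_n(\lambda_j)\to f_\alpha(E)\int f$. Applying this in dimension $n-1$, at the energies $E_n/\varrho$, gives the same limit for $\bE Z'$. By interlacing, $|Z-Z'|$ is bounded by the total variation of $f$. By \eqref{eq:match}, its negative part tends to $0$ in probability. The claim follows.

\emph{Step two: the Laplace functional.} Let $\phi_n(t)=\bE e^{-tZ}$ for $t\in[0,1]$. We use successively the invariance of $Z$, \eqref{eq:palm}, \eqref{eq:intensity} and the claim:
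\begin{align*}
-\phi_n'(t)&=\hat\bE\big[f_n(\lambda_j)e^{-tZ}\big]\\
&=\bE\Big[\ind_\Omega\,e^{-tZ'}\ n\,\bE_1\!\int f_ne^{-tf_n}\,d\mu_1\Big]+o(1)\\
&=\phi_n(t)\,f_\alpha(E)\int fe^{-tf}+o(1).
\end{align*}
The errors are bounded uniformly in $t$. Integrating this differential equation gives
$$\bE e^{-Z}\to\exp\Big(-f_\alpha(E)\int(1-e^{-f})\Big).$$
This is the Laplace functional of the Poisson process. Take $E_n=E=E_0$ to conclude. \qed

\appendix

\section{Concentration by removal of a row}

Let $L=\frac1n\sum_k\delta_{R_{kk}}$ and $L'=\frac1n(\delta_0+\sum_{k\ge2}\delta_{G_{kk}})$. We have $R_{kk}-G_{kk}=R_{1k}^2/R_{11}$, with the convention $G_{11}=0$. So the Ward identity gives
\begin{equation}\label{eq:W1}
W_1(L,L')\le\frac1n\sum_k\frac{|R_{1k}|^2}{|R_{11}|}\le\kappa .
\end{equation}

\begin{lemma}[Concentration for the diagonal of the resolvent]\label{le:delete}
Let $\cB$ be a set of laws on $\bar\bC_+$ with finite first moment, and let $\Delta$ be the $W_1$-distance to $\cB$. Let $F\ge0$ be continuous, $r>0$ and $0\le b<b'$. Assume one of the following:
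\begin{enumerate}
\item[(i)] $L(F)\ge b'$ if $\Delta(L)\le r$, and $\bE_1F(R_{11})\le b$ if $\Delta(L')\le r$;
\item[(ii)] $L(F)\le b$ if $\Delta(L)\le r$, and $\bE_1F(R_{11})\ge b'$ if $\Delta(L')\le r$.
\end{enumerate}
Then $\bP(L\in\cB)\le(b/b')^{\lfloor r/(2\kappa)\rfloor}$.
\end{lemma}

\begin{proof}
Let $\mathcal E_j=\{\Delta(L)\le2j\kappa\}$ and $\mathcal E_j'=\{\Delta(L')\le(2j+1)\kappa\}$. By \eqref{eq:W1}, $\mathcal E_j\subset\mathcal E_j'\subset\mathcal E_{j+1}$, and $\mathcal E_j'$ is determined by $B$. By exchangeability, $\bE[L(F);\mathcal E_j]=\bE[F(R_{11});\mathcal E_j]$. Let $2(j+1)\kappa\le r$. In case (i),
$$b'\,\bP(\mathcal E_j)\le\bE[F(R_{11});\mathcal E_j']\le b\,\bP(\mathcal E_j')\le b\,\bP(\mathcal E_{j+1}).$$
In case (ii),
$$b'\,\bP(\mathcal E_j)\le b'\,\bP(\mathcal E_j')\le\bE[F(R_{11});\mathcal E_{j+1}]\le b\,\bP(\mathcal E_{j+1}).$$
It remains to iterate.
\end{proof}

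\section{Poisson kernels}

\begin{lemma}[Approximation of test functions]\label{le:poisson}
Let $P_w(x)=\Im(x-w)^{-1}$ for $w\in\bC_+$. If $f$ is continuous with compact support and $\delta>0$, there is a finite real linear combination $h$ of the $P_w$ such that $|f-h|\le\delta P_i$ on $\bR$.
\end{lemma}

\begin{proof}
The functions $P_w/P_i$ are continuous on $\bR\cup\{\infty\}$. Under the Cayley transform they become the Poisson kernels of the disc. A signed measure which annihilates them has zero Poisson integral, so it is zero. Their span is therefore dense, and we approximate $f/P_i$.
\end{proof}

\section{The function $\Lambda_\alpha$}

\begin{lemma}[Properties of $M$ and $\Lambda_\alpha$]\label{le:Lambda}
If $\alpha\ge1$, then $M_{++}(1)=\infty$. If $\alpha<1$, then $M(s)$ is finite and continuous in $s\in(\alpha,1]$, and the largest eigenvalue of $M(1)$ is $\Lambda_\alpha(E)$. In this case $\Lambda_\alpha$ is continuous, $\Lambda_\alpha(0)>1$, $\Lambda_\alpha(E)\to0$ as $|E|\to\infty$, and $\{\Lambda_\alpha=1\}$ is finite.
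\end{lemma}

\begin{proof}
The first claim holds because $p_E$ is continuous and positive. Let $\alpha<1$, let $\gamma=(s+\alpha)/2$ and $\gamma'=(s-\alpha)/2$, and let $\mathrm B$ be the Beta function. Integrating in \eqref{eq:M} at fixed $\sigma u+\sigma'v$ gives
$$M_{\sigma\sigma}=\beta\,\mathrm B(1-\gamma,\gamma')\,a_\sigma,\qquad M_{-\sigma,\sigma}=\beta\,\mathrm B(\gamma',\alpha)\,a_\sigma+\beta\,\mathrm B(1-\gamma,\alpha)\,a_{-\sigma}.$$
At $s=1$ we have $1-\gamma=\gamma'=(1-\alpha)/2$. The reflection formula then gives $\mathrm B(\gamma',\alpha)=\mathrm B(\gamma',\gamma')/(2\sin\pi\beta)$, and \eqref{eq:Lambda} follows.

By \eqref{eq:moment},
$$a_+e^{-i\pi\beta}+a_-e^{i\pi\beta}=\varphi_{\alpha,E}(y(E)).$$
So $a_\pm$ are continuous, and they vanish at infinity by \eqref{eq:entire}, as $y(E)$ is bounded. By \eqref{eq:entire}, Lemma \ref{le:unique} and the implicit function theorem, they are real analytic on $\bR\setminus\{0\}$. The same is true of $\Lambda_\alpha$.

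At $E=0$ the integrals are explicit. They give $y(0)^{-2}=\Gamma(1+\beta)\Gamma(1-\beta)$, $a_+=a_-$, and
$$\Lambda_\alpha(0)=(1+\sin\pi\beta)\,\frac{\Gamma(\frac12-\beta)^2\,\Gamma(1+\beta)}{\pi\,\Gamma(1-\beta)}.$$
By log-convexity, $\Gamma(\frac12-\beta)\ge\sqrt\pi\,\Gamma(1-\beta)$. Hence $\Lambda_\alpha(0)\ge\Gamma(1-\beta)\Gamma(1+\beta)=\pi\beta/\sin\pi\beta>1$. The zeros of $\Lambda_\alpha-1$ therefore lie in a compact subset of $\bR\setminus\{0\}$, and they are isolated.
\end{proof}

\end{document}
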